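\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, enumerate, amsthm}
\usepackage{hyperref}

\title{Unimodal measurable pseudo-Anosov maps are Teichm\"uller maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{unnumthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\newtheorem{notn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hx}{\hat{x}}
\newcommand{\hmu}{\hat{\mu}}
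\newcommand{\PC}{\mathrm{PC}}
\newcommand{\thr}[1]{\left<#1\right>}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
Boyland, de Carvalho, and Hall showed that the core tent maps of slopes $\lambda\in(\sqrt2,2]$ give rise to a continuous family $F_\lambda$ of measurable pseudo-Anosov maps of the sphere, and asked whether these maps are quasiconformal for some complex structure. We prove that they are. The family is conjugate to a continuous family of Teichm\"uller maps of the Riemann sphere with distortion $\lambda^2$, and no conjugate of $F_\lambda$ has smaller distortion. The invariant turbulations are the trajectories of an integrable measurable quadratic differential, whose area element is the invariant measure and which varies continuously in $L^1$. For almost every parameter this differential is not meromorphic on any open set.
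\end{abstract}

\maketitle

\section{Introduction}

The invariant foliations of a pseudo-Anosov map are the trajectories of a quadratic differential. In the associated complex structure the map is quasiconformal, and its distortion, the square of its dilatation, is as small as its topology allows. This is the basis of Bers's approach to Thurston's classification~\cite{Bers}. In any attempt to complete the set of pseudo-Anosov maps of a surface, one would like to know whether this analytic structure survives in the limit.

Boyland, de Carvalho, and Hall~\cite{prime,mpa} carried out such a completion for maps modelled on unimodal interval maps. They constructed a continuous family of homeomorphisms $F_\lambda\colon S^2\to S^2$, for $\lambda\in(\sqrt2,2]$, each a quotient of the natural extension of the core tent map of slope~$\lambda$. The main theorem of~\cite{mpa} states that every $F_\lambda$ is \emph{measurable pseudo-Anosov}. In particular, it preserves an ambient measure~$\mu_\lambda$ and two \emph{turbulations}: partitions of full measure sets into immersed lines, called \emph{streamlines}, whose \emph{stream measures} are scaled by $\lambda^{\pm1}$. For typical parameters the turbulations have no foliated charts anywhere, so there is no evident way to write down a holomorphic coordinate. The first open question in~\cite{mpa} asks whether the complex structure and the quadratic differential exist nonetheless, and what the distortion is.

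We answer this question for every member of the family. The \emph{distortion} of a quasiconformal map is the essential supremum of the ratio of the singular values of its derivative. A \emph{horizontal} (respectively \emph{vertical}) \emph{trajectory} of a measurable quadratic differential $q(z)\,dz^2$ is a locally absolutely continuous curve~$\Gamma$ with $q(\Gamma)(\Gamma')^2=1$ (respectively $-1$) almost everywhere.

\begin{unnumthm}
There are a continuously varying family of homeomorphisms $u_\lambda\colon S^2\to\hC$ and an $L^1$-continuous family of measurable quadratic differentials $q_\lambda$ on~$\hC$, for $\lambda\in(\sqrt2,2]$, such that the maps $G_\lambda=u_\lambda F_\lambda u_\lambda^{-1}$ have the following properties.
\begin{enumerate}[(a)]
\item $q_\lambda$ is non-zero almost everywhere, and $G_\lambda$ is quasiconformal with Beltrami coefficient
\[
\frac{\lambda^2-1}{\lambda^2+1}\,\frac{\overline{q_\lambda}}{|q_\lambda|}.
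\]
For each $n\in\Z$, the distortion of $G_\lambda^n$ is $\lambda^{2|n|}$.
\item $|q_\lambda|=(u_\lambda)_*\mu_\lambda$. The unstable and stable streamlines through almost every point, parametrized by stream measure, are sent by $u_\lambda$ to horizontal and vertical trajectories of~$q_\lambda$.
\item Every quasiconformal map which is topologically conjugate to $F_\lambda$ has distortion at least~$\lambda^2$. If $w$ is quasiconformal and $wG_\lambda w^{-1}$ has distortion~$\lambda^2$, then the Beltrami coefficient of~$w$ is a real constant multiple of $\overline{q_\lambda}/|q_\lambda|$.
\item For a dense set of parameters, $q_\lambda$ is holomorphic outside a countable compact set. For a dense $G_\delta$, full measure set of parameters, there is no open set on which it agrees almost everywhere with a meromorphic differential.
\end{enumerate}
\end{unnumthm}

Thus the family in the main theorem of~\cite{mpa} can be taken to consist of extremal quasiconformal maps, with ambient measures equivalent to Lebesgue measure.

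\subsection*{Connections with paper surfaces}

The closest earlier results are those of de Carvalho and Hall. In~\cite{gpa} they constructed the complex structure and the quadratic differential for post-critically finite tent maps, which form a countable set. In~\cite{origami,paper} they studied surfaces obtained by gluing the boundary of a polygon to itself, and bounded the modulus of continuity of the uniformizing map in terms of the polygon and of the \emph{scar}, the image of its boundary. They used this in~\cite{origami} to show that a sequence of pseudo-Anosov maps converges to the tight horseshoe, the case $\lambda=2$ (see also~\cite{BCGH}), and they anticipated there that limits in general should be Teichm\"uller maps for $L^1$ limits of meromorphic differentials. Growth of area in such surfaces has recently been studied by Vasconcelos~\cite{Vas}.

Both the strategy of taking limits of uniformized post-critically finite maps and the use of the scar come from these papers. The difficulty at a typical parameter is that the singularities of the approximating surfaces become dense. We deal with this by using $F^{-n}$ to turn a question at scale $\lambda^{-n}$ into a question about the scar at scale $\lambda^{-2n}$. The singularities off the scar are controlled all at once by the observation that a definite proportion of unstable arcs cross the whole surface without folding (Lemma~\ref{lem:mass}). The measure on arcs used there is closely related to Hofbauer's Markov extension~\cite{Hof}.

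\subsection*{Open questions}

We do not know whether every measurable pseudo-Anosov map, in the generality of~\cite{dyn,mpa}, is conjugate to a quasiconformal map. We also leave open the question from~\cite{mpa} of conjugacy to diffeomorphisms, and the question of whether the second statement of~(c) holds for every orientation-preserving homeomorphism~$w$.

\subsection*{Structure of the paper}

Section~\ref{sec:background} collects the results which we quote. In Section~\ref{sec:scar} we give a formula for the metric on the scar and estimate the size of its balls. In Section~\ref{sec:markov} we uniformize a dense set of post-critically finite maps, with estimates which are locally uniform in~$\lambda$. Section~\ref{sec:limits} shows that these uniformizations converge at every parameter, and identifies the limit. The proof of the theorem is completed in Section~\ref{sec:proof}.

\section{Background}\label{sec:background}

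We omit the subscript $\lambda$ when possible. Throughout, $\Lambda\subset(\sqrt2,2]$ is an arbitrary compact interval of parameters, and $C$ denotes positive constants which depend only on~$\Lambda$ unless otherwise stated. Results of~\cite{mpa} are numbered as in its arXiv version of March 2025.

\subsection{Tent maps and their measures}

We rescale the core interval to $I=[0,1]$, which multiplies the two stream measures of~\cite{mpa} by reciprocal constants. The theorem refers to this normalization. The tent map is then
\[
f(x)=\min(\lambda x+2-\lambda,\ \lambda(1-x)),
\]
with turning point $c=1-1/\lambda$. Every non-trivial interval is mapped onto~$I$ by some iterate. We write $\PC=\{f^r(c):r\ge1\}$, which contains $0$ and $1$, and $\hx=2c-x$ for $x\in[0,2c]$.

The inverse limit $\hI\subset I^\N$ consists of the \emph{threads} $\bx=\thr{x_0,x_1,\dots}$ with $f(x_{r+1})=x_r$, and $\hf(\bx)=\thr{f(x_0),x_0,x_1,\dots}$. We write $\pi_0(\bx)=x_0$ and $[x]=\pi_0^{-1}(x)$. The set $\hf^n[y]$ consists of the threads with $x_n=y$, so its diameter tends to~$0$ uniformly as $n\to\infty$.

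\begin{defns}[Itinerary, horizontal arc]
A sequence $\omega\in\{0,1\}^\N$ is an \emph{itinerary} of $\bx$ if $x_{r+1}\le c$ whenever $\omega_r=0$, and $x_{r+1}\ge c$ whenever $\omega_r=1$. In this case we write $\bx=(x_0,\omega)$. The set $I_\omega$ of those $x$ for which $(x,\omega)$ exists is a closed interval, possibly degenerate or empty, on which the $r$th coordinate of $(x,\omega)$ is affine with slope $\pm\lambda^{-r}$. If $I_\omega$ has interior, we call $x\mapsto(x,\omega)$ a \emph{horizontal arc}.
\end{defns}

Itineraries carry the unimodal order $\preceq$: those starting with $0$ precede those starting with~$1$, and prepending $0$ preserves the order while prepending $1$ reverses it. If $x\notin\PC$, then $[x]$ is a Cantor set whose points have unique itineraries, so it is totally ordered. Its least and greatest points are called \emph{extreme}, and two points with no other between them are called \emph{consecutive}.

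The following summarizes Section~3.3 of~\cite{mpa}, which is based on~\cite{typical}.

\begin{thm}\label{thm:measures}\mbox{}
\begin{enumerate}[(a)]
\item $f$ has a unique absolutely continuous invariant probability measure $\varphi\,dx$, and $\varphi$ is bounded and bounded away from zero. It lifts to an ergodic, fully supported $\hf$-invariant measure $\hmu$ on~$\hI$.
\item For $x\notin\PC$ there is a non-atomic measure $\alpha_x$ with support $[x]$, which gives mass $\lambda^{-n}\varphi(y)$ to $\hf^n[y]$ whenever $f^n(y)=x$. Moreover $\hmu=\int_I\alpha_x\,dx$.
\item The $\alpha_x$-measure of a Borel union of horizontal arcs which all cross an interval $J$ is independent of $x\in J\setminus\PC$. Almost every thread is interior to a horizontal arc.
\end{enumerate}
\end{thm}

\begin{notn}[$\nu$, $\psi$]
By (c), the $\alpha_x$ fit together to give a non-atomic $\sigma$-finite measure $\nu$ on the set of itineraries of horizontal arcs, such that $\hmu=dx\times\nu$ in the coordinates $(x,\omega)$. By (b), prepending a symbol multiplies $\nu$ by $1/\lambda$, as long as the result is again the itinerary of a horizontal arc.

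For $x_0\notin\PC$ we write $\psi(\bx)=\alpha_{x_0}\{\by\in[x_0]:\by\preceq\bx\}$. Thus $\psi$ maps $[x_0]$ continuously onto $[0,\varphi(x_0)]$, identifying exactly the consecutive pairs.
\end{notn}

\subsection{The outside map and the semi-conjugacy}

Let $S=\R/2\Z$. Each $x\in I$ has two \emph{lifts} $x_\ell=x$ and $x_u=-x$ in $S$, and $\tau\colon S\to I$ sends both to~$x$. Let $\gamma$ be the open arc $(2/\lambda,2)=\{x_u:0<x<2c\}$. The \emph{outside map} $B\colon S\to S$ is given by
\[
B(s)=\lambda s+2-\lambda\quad(0\le s\le 2/\lambda),\qquad B(s)=B(0)\quad(s\in\gamma).
\]
It satisfies $\tau B=f\tau$ outside $\gamma$. We write $\Pi$ for the non-empty set of points whose orbits never enter $\gamma$, and $\Theta$ for the bijection $B\colon[0,2/\lambda)\to S$.

\begin{notn}[$\be$, $\cB(s)$, $\cB$]
Let $\be(s)=\thr{\tau s,\tau\Theta^{-1}s,\tau\Theta^{-2}s,\dots}$. For $0<x<1$, the threads $\be(x_\ell)$ and $\be(x_u)$ realize the least and greatest itineraries of points of~$[x]$ \cite[Section~4]{mpa}. Let $\cB(s)$ be the set of all threads $\thr{\tau s_0,\tau s_1,\dots}$ with $s_0=s$, $B(s_{j+1})=s_j$, and $s_{j+1}\notin\gamma$. Then $\cB(s)=\{\be(s)\}$ if $\tau s\notin\PC$. We write $\cB=\bigcup_{s}\cB(s)$, and note that $\{(\lambda,\bx):\bx\in\cB_\lambda\}$ is closed.
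\end{notn}

\begin{thm}[\cite{prime}]\label{thm:fibers}
There are surjections $g=g_\lambda\colon\hI\to S^2$ with $g\hf=Fg$, such that $g_\lambda(\bx)$ is jointly continuous in $(\lambda,\bx)$. The following sets are fibers of $g$, and all other fibers are points.
\begin{enumerate}[(i)]
\item The set $\bigcup_{s\in\Pi}\cB(s)$, whose image is a fixed point $p_*$ of $F$.
\item The sets $\hf^r(\cB(x_u)\cup\cB(\hx_u))$, for $0<x\le c$ and $r\in\Z$. Each has at most three points.
\end{enumerate}
\end{thm}

Joint continuity is part of the construction of the family in Section~5 of~\cite{prime} (see Figure~15 there). The list of fibers is Remark~5.17 of~\cite{prime}, as restated in Lemmas~5.4 and~6.1, Theorem~6.4, and Section~6.4 of~\cite{mpa}. We have only written the various cases in a common notation: (i) is the periodic orbit, Cantor set, or countable set which is collapsed there, and (ii) gathers the remaining classes. For $\lambda=2$ these are the identifications of the tight horseshoe.

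\begin{rems}\label{rems:g}\mbox{}
\begin{enumerate}[(a)]
\item The non-trivial fibers of $g$ lie in the $\hmu$-null set $\bigcup_r\hf^r(\cB)$. We therefore regard measurable functions on $(\hI,\hmu)$ as functions on $(S^2,\mu)$, where $\mu=g_*\hmu$ is the ambient measure.
\item If $x\notin\PC$, then the fibers of type~(ii) with $r>0$ which lie in $[x]$ are exactly its consecutive pairs \cite[Lemma~4.3]{mpa}. No other non-extreme point of $[x]$ is identified with anything.
\item The unstable streamlines of~\cite{mpa} are unions of images of horizontal arcs, measured by $dx$. The stable streamlines are unions of arcs $g([x])$, measured by $\alpha_x$.
\item $f$ has a fixed point $y=\lambda/(1+\lambda)\in(c,2c)$, and a point $y'\in(0,c)$ of period two. Since $B(y_\ell)=y_u\in\gamma$ and $B^2(y'_\ell)=y'_u\in\gamma$, the three corresponding periodic threads are not in $\cB$. Their $g$-images are therefore distinct. We call them the \emph{marked points}. They vary continuously with $\lambda$.
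\end{enumerate}
\end{rems}

\begin{defn}[Markov parameter]
A parameter is \emph{Markov} if $\PC$ is finite and the $B$-orbit of $0$ enters $\gamma$, first at a point $z_u$ with $z\ne c$.
\end{defn}

These are the post-critically finite parameters of \emph{general type} in~\cite{mpa}. They are dense, because post-critically finite parameters are dense~\cite{prime} and those of general type contain an open dense set \cite[Theorems~4.7--4.9]{mpa}. For a Markov parameter, the fiber~(i) is $\be(\Pi)$. On $\gamma\setminus\{z_u\}$ the map $\be$ is continuous and $\cB(s)=\{\be(s)\}$, while $\cB(z_u)$ consists of the two one-sided limits of $\be$ at $z_u$. These facts are immediate from the definitions, since $\Theta^{-1}$ is discontinuous only at $B(0)$.

\subsection{Analytic tools}

We identify $\hC$ with the unit sphere in $\R^3$, with area measure $A$. Besides the basic theory of quasiconformal maps~\cite{LV}, we use the following standard facts about a continuous function $Y$ of class $W^{1,2}_{\mathrm{loc}}$ on an open subset of~$\hC$.

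\begin{enumerate}
\item[(A1)] Suppose that $Y$ is defined on all of $\hC$, and equals $0$ and $1$ on connected sets of diameter at least $\epsilon$. Then $\int|\nabla Y|^2dA$ has a positive lower bound depending only on $\epsilon$, and the bound tends to infinity as the distance between the two sets tends to~$0$~\cite{Vai}.
\item[(A2)] There is a Borel function $\phi\ge0$ in $L^2(A)$ such that $Y$ is absolutely continuous and satisfies the chain rule along each compact rectifiable curve in its domain on which $\int\phi\,ds<\infty$~\cite{Fug}.
\item[(A3)] $\int_U|\nabla Y|\,dA\le\int_\R\cH^1(U\cap\{Y=t\})\,dt$ for open sets $U$. This follows from the coarea formula for functions of bounded variation~\cite{EG}.
\end{enumerate}

A continuous function which is locally Lipschitz outside a countable compact set, with square integrable gradient, is in $W^{1,2}$, since almost every line misses the set.

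\section{The scar}\label{sec:scar}

The scar $g(\cB)$ is a tree obtained by folding up the circle $S$. We do not need its topology, only a formula for its metric, from which we extract a way to measure the distance between threads at each scale.

\begin{notn}[$\gamma_k$, $\beta$, $\rho$, $D$, $\delta_n$]
Let $\gamma_k$ be the set of points of $S$ whose orbits first enter $\gamma$ at time $k\ge0$. The map $B^k\colon\gamma_k\to\gamma$ has slope $\lambda^k$ and is bijective apart from finitely many points. Hence $|\gamma_k|=2c\lambda^{-k}$, and the $\gamma_k$ have full measure in~$S$. Define
\[
\beta_0(s)=\dist(s,S\setminus\gamma),\qquad \beta_k=\lambda^{-k}\beta_0\circ B^k,\qquad \beta=\sum_{k\ge0}\beta_k,
\]
\[
\rho(s,t)=\sum_{k\ge0}|\beta_k(s)-\beta_k(t)|,\qquad D(x,y)=\min\{\rho(s,t):\tau s=x,\ \tau t=y\}.
\]
We write $\delta_n=\lambda^{-2n}$.
\end{notn}

These functions are jointly continuous in $\lambda$ and their arguments. The function $\rho$ is a pseudo-metric, and $\beta(s)=\rho(s,t)$ for every $t\in\Pi$. Since $\beta_k$ has slope $\pm1$ on $\gamma_k$ and $0$ almost everywhere else, $\rho$ is at most the distance in $S$. The function $D$ need not satisfy the triangle inequality.

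\begin{lem}\label{lem:D}\mbox{}
\begin{enumerate}[(a)]
\item $D(f(x),f(y))\le\lambda D(x,y)$.
\item If $\rho(s,t)=0$ then $g(\be(s))=g(\be(t))$.
\item A fiber of $g$ which is not contained in a single $[x]$ is contained in the union of the sets $\cB(s)$ over a set of $\rho$-diameter zero.
\end{enumerate}
In particular, $D(x,y)=0$ if and only if $g([x])$ meets $g([y])$.
\end{lem}

\begin{proof}
Put $\tilde s=B(s)+\lambda\beta_0(s)$. Then $\tau\tilde s=f(\tau s)$, both on and off $\gamma$. We have
\[
\rho(\tilde s,\tilde t)\le\rho(Bs,Bt)+\lambda|\beta_0(s)-\beta_0(t)|=\lambda\rho(s,t):
\]
the inequality is clear if at most one of $s,t$ is in $\gamma$, and if both are then $Bs=Bt$. This gives~(a).

Next, $\rho(s,t)=0$ exactly when $s,t\in\Pi$, or when $s,t\in\gamma_k$ for some $k$ and $B^ks,B^kt\in\{x_u,\hx_u\}$ for some $x$. So (b) follows from Theorem~\ref{thm:fibers}. So does (c), because each fiber of type~(ii) with $r>0$ lies in a single $[x]$.
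\end{proof}

\begin{lem}[Balls in the scar]\label{lem:balls}
The set $\{s:\rho(s,s_0)\le r\}$ has measure at most $Cr\log(2+1/r)$. If $\beta(s_0)\ge5r$, then it has measure at most $20r$.
\end{lem}

\begin{proof}
On this ball, $\beta_k$ takes values in an interval of length $2r$. So the ball meets $\gamma_k$ in measure at most $\min(4r,\lambda^{-k})$, and summing over $k$ gives the first bound.

Suppose that $\beta(s_0)\ge5r$, and that the ball contains points $s\in\gamma_k$ and $t\in\gamma_l$ with $l>k$. Then $\beta_k(t)=0$, so $\beta_k(s)\le2r$. Since $B^{k+1}(s)=B(0)$, we have $\beta(s)=\beta_k(s)+\lambda^{-k}\beta(0)$. Therefore
\[
\beta(s_0)-3r\le\lambda^{-k}\beta(0)\le\beta(s_0)+r.
\]
The ratio of these bounds is at most $3<\lambda^4$, which leaves at most four values of $k$. Hence the ball meets at most five of the $\gamma_k$.
\end{proof}

We give $S^2$ its round metric $d$.

\begin{lem}[Scales]\label{lem:scales}
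The following hold uniformly for $\lambda\in\Lambda$.
\begin{enumerate}[(a)]
\item Given $L,\epsilon>0$, there is $n_0$ such that $d(g\bx,g\by)<\epsilon$ whenever $D(x_n,y_n)\le L\delta_n$ for some $n\ge n_0$.
\item Given $n$, there is $\eta>0$ such that $D(x_n,y_n)\le\delta_n$ whenever $d(g\bx,g\by)<\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
If $D(x_n,y_n)\le L\delta_n$, then $D(x_m,y_m)\le L\lambda^{-n}$ for all $m\le n$, by Lemma~\ref{lem:D}(a). If (a) failed, a limit of counterexamples would give a parameter and threads with $g\bx\ne g\by$ and $D(x_m,y_m)=0$ for all $m$. The sets $g(\hf^m[x_m])$ and $g(\hf^m[y_m])$ would then intersect, while shrinking to $g\bx$ and $g\by$, which is impossible.

If (b) failed, a limit of counterexamples would have $g\bx=g\by$ and $D(x_n,y_n)>0$. This contradicts Lemma~\ref{lem:D}, applied to $\hf^{-n}\bx$ and $\hf^{-n}\by$.
\end{proof}

\begin{notn}[$\Omega$, $X$]
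Let $\Omega=S^2\setminus g(\cB)$, an open set of full $\mu$-measure. By Lemma~\ref{lem:D}(c), the formula $X(g\bx)=x_0$ defines a function on $\Omega$. The set $\{(\lambda,p):p\in\Omega_\lambda\}$ is open, and $X$ is jointly continuous on it.
\end{notn}

\section{The Markov case}\label{sec:markov}

In this section $\lambda\in\Lambda$ is Markov. The existence of a complex structure in this case is due to de Carvalho and Hall~\cite{gpa}. We construct it again, because we need it in the coordinates $(x_0,\psi)$ and with uniform estimates.

\subsection{Full arcs}

Let $J$ be one of the finitely many components of $I\setminus\PC$. The inverse branches of $f$ along any thread over $J$ extend over all of~$J$, so each $I_\omega$ which meets $J$ contains it. Thus $\varphi(x)=\nu\{\omega:x\in I_\omega\}$ is constant on $J$, and $\psi(x,\omega)$ is independent of $x\in J$. In particular the total mass $M$ of $\nu$ is finite. We say that $\omega$ is \emph{full} if $I_\omega=I$, and write $m_0$ for the mass of the full itineraries.

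\begin{lem}\label{lem:mass}
$1-2/\lambda^2\le m_0\le\varphi\le M\le(1-2/\lambda^2)^{-1}$, and the total variation of $\varphi$ is at most $2M$.
\end{lem}

\begin{proof}
We have $I_{0\omega}=f(I_\omega\cap[0,c])$ and $I_{1\omega}=f(I_\omega\cap[c,1])$. Let $\kappa$ be the mass of those $\omega$ for which $c$ is interior to $I_\omega$. Each of these gives rise to two horizontal arcs, and each other horizontal arc gives rise to one. Hence $\lambda M=M+\kappa$.

The two arcs in the first case both reach $1$, so the arcs which reach $1$ have mass at least $2\kappa/\lambda$. Prepending the symbol $1$ to these shows that the arcs which reach $0$ have mass at least $2\kappa/\lambda^2$. Therefore
\[
m_0\ge\frac{2\kappa}{\lambda}+\frac{2\kappa}{\lambda^2}-M=\Big(1-\frac{2}{\lambda^2}\Big)M.
\]
Since $\varphi=\int 1_{I_\omega}\,d\nu$ and $\int_I\varphi\,dx=1$, the remaining statements follow.
\end{proof}

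\subsection{Charts}

For $J$ as above, let $W_J$ be the $g$-image of the set of non-extreme points over $J$. Following \cite[Section~6.3]{mpa}, we define for each $n\in\Z$ a \emph{chart of level $n$} on $F^n(W_J)$ by
\[
\zeta(F^ng\bx)=\lambda^nx_0+i\lambda^{-n}\psi(\bx).
\]

\begin{lem}\label{lem:charts}\mbox{}
\begin{enumerate}[(a)]
\item The charts are homeomorphisms from open sets onto open rectangles, and their transition maps are locally of the form $\pm\zeta+\mathrm{const}$. In the charts, $\mu$ is Lebesgue measure and $F$ has derivative $\pm\operatorname{diag}(\lambda,1/\lambda)$.
\item The set $E$ of points which lie in no chart is compact and countable.
\item Fix $n$. In any chart, all but countably many horizontal and vertical segments are covered, apart from finitely many points, by charts of level~$n$.
\end{enumerate}
\end{lem}

\begin{proof}
By Remarks~\ref{rems:g}(b), the non-extreme points over $J$ form an open union of fibers of $g$, on which $x_0+i\psi$ makes the same identifications as $g$. So $\zeta$ is a continuous bijection onto an open rectangle, and hence a homeomorphism.

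Suppose that $x_0$ and $f^j(x_0)$ are not in $\PC$, where $j>0$. Near $\bx$, the map $\hf^j$ prepends a fixed word to the itinerary. It acts on $x_0$ with slope $\pm\lambda^j$, and on $\psi$ with slope $\pm\lambda^{-j}$. The two signs agree, both being given by the parity of the word. This and Theorem~\ref{thm:measures} prove~(a).

If $g\bx\in E$, then each $\hf^j\bx$ either lies over $\PC$ or is extreme. Only finitely many threads have all their iterates over $\PC$. If no iterate is over $\PC$, then $\bx\in\be(\Pi)$ and $g\bx=p_*$. Otherwise some iterate is an extreme point over the finite set $f^{-1}(\PC)\setminus\PC$. This proves~(b).

For (c), discard the vertical segments over the grand orbit of $c$. Seen at level $n$, each other vertical segment lies in finitely many fibers $[y]$ with $y\notin\PC$, and each of these has two extreme points. A horizontal segment, seen at level $n$, lies over $\PC$ at finitely many points. Its other points are non-extreme unless their itinerary belongs to a certain finite set, and this excludes only finitely many segments.
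\end{proof}

Gradients of functions on $S^2$ are taken in these charts. By (c), a continuous function whose gradient is bounded in the charts of one level is locally Lipschitz in every chart. In particular $X$ is locally Lipschitz on $\Omega\setminus E$, with $|\nabla X|=1$ almost everywhere. We call a function on $S^2$ \emph{admissible} if it is continuous, and locally Lipschitz in the charts with bounded gradient.

\subsection{Cut-off functions}

\begin{lem}\label{lem:cutoff}
Let $Z\subset I$ be closed and non-empty, and let $n\ge1$. There is an admissible function $\Phi\colon S^2\to[0,1]$ with $|\nabla\Phi|\le C\lambda^n$, such that $\Phi(g\by)=1$ if $\dist(y_n,Z)\le\delta_n$, and $\Phi(g\by)=0$ if $D(y_n,Z)\ge2\delta_n$.
\end{lem}

\begin{proof}
For a thread $\bx$ with $0<x_0<1$ and itinerary $\omega$, define
\[
\theta(\bx)=m_0^{-1}\,\nu\{\omega'\text{ full}:\omega'\preceq\omega\}.
\]
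This does not depend on the choice of $\omega$. Indeed, if there is a choice, let $r\ge1$ be least with $x_r=c$. All itineraries of $\bx$ begin with the same word of length $r-1$, and $x_{r-1}=1$. No full itinerary $\omega'$ begins with this word, since otherwise the coordinate of $(x,\omega')$ with index $r-1$ would be a non-constant affine function $I\to I$ taking the value $1$ at the interior point~$x_0$.

As $\nu$ is non-atomic, $\theta$ is continuous. It is constant along horizontal arcs, and on each fiber $[x]$ with $x\notin\PC$ it is a $1/m_0$-Lipschitz function of~$\psi$. Moreover $\theta(\be(x_\ell))=0$ and $\theta(\be(x_u))=1$.

Let $\xi\colon S\to[0,1]$ be the truncation to $[0,1]$ of $2-\rho(\,\cdot\,,\tau^{-1}Z)/\delta_n$, and put
\[
\Phi_0(\bx)=(1-\theta(\bx))\,\xi((x_0)_\ell)+\theta(\bx)\,\xi((x_0)_u).
\]
This extends continuously to $\hI$, because the two lifts of $x_0$ coincide when $x_0\in\{0,1\}$. It satisfies $\Phi_0\circ\be=\xi$.

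We check that $\Phi_0$ is constant on the fibers of $g$. This is clear for the fiber $\be(\Pi)$. For $r\in\Z$, we have
\[
\Phi_0(\hf^r\be(x_u))=\Phi_0(\hf^r\be(\hx_u))
\]
for all but finitely many $x\in(0,c)$. When $r\le0$ this is because $\rho(\Theta^rx_u,\Theta^r\hx_u)=0$, and when $r>0$ it is because the two points are consecutive. Taking one-sided limits in $x$, and recalling that $\be$ is continuous at $\hat z_u$, we obtain constancy on every fiber of type~(ii).

Now define $\Phi(g\by)=\Phi_0(\hf^{-n}\by)$. This takes the required values. In a chart of level $n$, its horizontal derivative is at most $\lambda^{-n}/\delta_n=\lambda^n$, and its vertical derivative is at most $\lambda^n/m_0$. The result follows from Lemmas~\ref{lem:mass} and~\ref{lem:charts}(c).
\end{proof}

\begin{lem}[Points have uniformly small capacity]\label{lem:capacity}
For every $\epsilon>0$ there is $\eta>0$ with the following property. For each Markov $\lambda\in\Lambda$ and each $p\in S^2$, there is an admissible function $\Psi$ which is $1$ on the disk of radius $\eta$ about $p$, is $0$ outside the disk of radius $\epsilon$, and satisfies $\int|\nabla\Psi|^2d\mu<\epsilon$.
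\end{lem}

\begin{proof}
Let $p=g\bx$, and define
\[
Z_n=\{y:D(y,x_n)\le\delta_n\},\qquad Z_n^*=\{y:D(y,Z_n)\le2\delta_n\}.
\]
We claim that $|Z_n^*|\le Cn\delta_n$. By Lemma~\ref{lem:balls}, the $\delta_n$-neighborhood of $Z_n$ in $I$ has measure at most $Cn\delta_n$. So a maximal $\delta_n$-separated subset of $Z_n$ has at most $Cn$ points, and $Z_n^*$ is covered by the $\tau$-images of the $\rho$-balls of radius $3\delta_n$ about their lifts. By Lemma~\ref{lem:balls} again, each such ball either has measure at most $60\delta_n$, or lies in the single ball $\{\beta\le18\delta_n\}$, which has measure at most $Cn\delta_n$. The claim follows.

Let $\Phi_n$ be the function given by Lemma~\ref{lem:cutoff} for $Z_n$ and $n$. Applying Lemma~\ref{lem:scales}(a) twice gives $n_0$ such that $\Phi_n$ vanishes outside the disk of radius $\epsilon$ for all $n\ge n_0$. For $n_1>n_0$ put
\[
\sigma=\sum_{n=n_0}^{n_1}\frac1n,\qquad\Psi=\frac1\sigma\sum_{n=n_0}^{n_1}\frac{\Phi_n}{n}.
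\]
By the claim and Lemma~\ref{lem:mass}, $\mu\{\Phi_n\ne0\}\le Cn\delta_n$. Hence $\int|\nabla\Phi_m||\nabla\Phi_n|\,d\mu\le Cn\lambda^{m-n}$ for $m\le n$, and
\[
\int|\nabla\Psi|^2d\mu\le\frac{C}{\sigma^2}\sum_{m=n_0}^{n_1}\frac1m\sum_{n\ge m}\lambda^{m-n}\le\frac C\sigma.
\]
Choose $n_1$ so that $C/\sigma<\epsilon$. Lemma~\ref{lem:scales}(b) then provides $\eta$.
\end{proof}

\subsection{Uniformization}

\begin{thm}\label{thm:markov}
There is an orientation-preserving homeomorphism $u\colon S^2\to\hC$ which is holomorphic in all of the charts (or in all of their complex conjugates), and which sends the marked fixed point to $0$ and the other marked points, in a fixed order, to $\pm1$. The map $G=uFu^{-1}$ is $\lambda^2$-quasiconformal. If $\Phi$ is admissible, then $\Phi u^{-1}\in W^{1,2}$ and
\begin{equation}\label{eq:energy}
|\nabla(\Phi u^{-1})|^2A=u_*(|\nabla\Phi|^2\mu).
\end{equation}
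\end{thm}

\begin{proof}
The charts make $S^2\setminus E$ a connected planar Riemann surface. Conjugating them if necessary, we may assume that they are positively oriented. By Koebe's uniformization theorem~\cite{AS} there is a conformal embedding $u\colon S^2\setminus E\to\hC$. As $E$ is totally disconnected, $u^{-1}$ extends to a continuous map $h\colon\hC\to S^2$, whose fibers over $E$ are the components of the complement of the image of~$u$.

Let $E'\subset E$ be the set of points with non-trivial fibers, and suppose that it is non-empty. Its closure is countable and compact, so has an isolated point $p$, which belongs to $E'$. Take $\Psi$ from Lemma~\ref{lem:capacity}, with $\epsilon$ so small that the rest of $\overline{E'}$ is at distance greater than $\epsilon$ from $p$. Then $\Psi h$ is locally constant near $h^{-1}(\overline{E'})$, so it is locally Lipschitz outside a countable compact set. By conformal invariance it has energy less than $\epsilon$. It equals $1$ on the non-trivial continuum $h^{-1}(p)$, and $0$ on a disk which is independent of $\epsilon$. For small $\epsilon$ this contradicts~(A1).

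Thus $u$ extends to a homeomorphism, which we normalize by a M\"obius transformation. The remaining statements hold outside the countable compact set $u(E)$, by Lemma~\ref{lem:charts} and conformal invariance, and this set is removable.
\end{proof}

\section{Limits of Markov parameters}\label{sec:limits}

Now let $\lambda$ be arbitrary, and let $\lambda_k\to\lambda$ be a sequence of Markov parameters in $\Lambda$. Objects associated with $\lambda_k$ carry the subscript $k$. We proceed in four steps.
\begin{itemize}
\item A subsequence of the $u_k$ converges to a homeomorphism $u$ (Section~\ref{sec:compact}).
\item $u$ sends $\mu$-null sets to sets of zero area (Section~\ref{sec:tiles}).
\item $u$ satisfies the Cauchy--Riemann equations along the streamlines (Section~\ref{sec:CR}).
\item $u$ does not depend on the sequence or the subsequence (Section~\ref{sec:unique}).
\end{itemize}

\subsection{Compactness}\label{sec:compact}

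By Lemma~\ref{lem:mass} and Helly's theorem, we may pass to a subsequence along which $\varphi_k$ converges boundedly almost everywhere. The limit is an $f$-invariant probability density, so it is $\varphi$. Any weak limit of the $\hmu_k$ is carried by $\hI$ and has all of its marginals equal to $\varphi\,dx$. Hence $\hmu_k\to\hmu$ and $\mu_k\to\mu$ weakly (compare~\cite{stat}).

Every limit of threads of $\hI_k$ is in $\hI$. Conversely, every $\bx\in\hI$ is such a limit: take threads of $\hI_k$ which agree with $\bx$ in a coordinate of large index. If $x_0\notin\PC$, then the approximating threads can instead be taken in $[x_0]$, by following the same inverse branches, since no $x_r$ with $r\ge1$ is $0$, $c$, or $1$.

\begin{lem}\label{lem:limit}
The maps $u_k$ are equicontinuous. Any subsequential limit $u$ is an orientation-preserving homeomorphism, and $G=uFu^{-1}$ is $\lambda^2$-quasiconformal.
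\end{lem}

\begin{proof}
If $\epsilon$ is small, the complement of any disk of radius $\epsilon$ contains two marked points, so its $u_k$-image has diameter at least $1$. By Lemma~\ref{lem:capacity}, \eqref{eq:energy}, and~(A1), the images of disks of radius $\eta$ therefore have diameters which tend to zero with $\epsilon$, uniformly in $k$.

Suppose that $u_k\to u$, which is then surjective. The maps $G_k$ are $\lambda_k^2$-quasiconformal and permute $\{0,1,-1\}$, so a further subsequence converges to a $\lambda^2$-quasiconformal homeomorphism $G$ with $Gu=uF$.

The map $u$ is not constant on any non-empty open set $U$. If it were, its value would be $G$-periodic, by Poincar\'e recurrence. Since the orbit of $U$ is dense, by ergodicity, $u$ would take only finitely many values.

Suppose that $u(p)=u(p')$ with $p\ne p'$. Lemma~\ref{lem:capacity} gives functions of bounded energy which are $1$ and $0$ on fixed disks about $p$ and $p'$. The $u_k$-images of these disks have diameters bounded below, and the distance between them tends to zero. This contradicts~(A1).
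\end{proof}

We call any map $u$ obtained in this way a \emph{limit uniformization}, and assume from now on that $u_k\to u$. We write $u^*A$ for the measure $U\mapsto A(u(U))$ on~$S^2$.

\subsection{Tiles}\label{sec:tiles}

\begin{defns}[Tile, star, regular tile]
For $n\ge1$ and $x\in I$, the \emph{tile} of level $n$ with center $x$ and its \emph{star} are
\[
T=g\{\by:|y_n-x|<\delta_n\},\qquad T^*=g\{\by:D(y_n,x)\le2\delta_n\}.
\]
The tile is \emph{regular} if $\beta>20\delta_n$ at both lifts of $x$. For $K\subset S^2$, we write $\mathcal T_n(K)$ for the collection of tiles of level $n$ which meet $K$ and have centers in $\delta_n\Z$. These tiles cover~$K$.
\end{defns}

By Lemma~\ref{lem:scales}(a), the diameters of stars tend to zero uniformly as $n\to\infty$.

\begin{lem}\label{lem:tiles}
Let $K\subset S^2\setminus\{p_*\}$ be compact, and let $N\subset S^2$ be a compact set, possibly empty, with $\mu(N)=0$. Then
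\[
\limsup_{n\to\infty}\sum_{T\in\mathcal T_n(K)}(\diam u(T))^2\le C\,u^*A(K\setminus N).
\]
In particular, $u^*A$ is absolutely continuous with respect to $\mu$.
\end{lem}

\begin{proof}
Consider first a regular tile $T$ for one of the Markov parameters, omitting the subscript $k$. It is connected: the arcs $F^ng([y])$ with $|y-x|<\delta_n$ and $y\notin\PC$ are dense in it, and all of them meet the image of one full horizontal arc. Lemmas~\ref{lem:balls} and~\ref{lem:mass} give $\mu(T^*)\le C\delta_n$. So the function $\Phi$ of Lemma~\ref{lem:cutoff}, with $Z=\{x\}$, has energy at most $C$. It is $1$ on $T$ and $0$ outside~$T^*$.

For $n$ large, independently of $k$, the set $u(T^*)$ is small by equicontinuity. In a coordinate about it, integrate $|\nabla(\Phi u^{-1})|$ along the lines perpendicular to a diameter of $u(T)$. This gives $\diam u(T)\le C\int|\nabla(\Phi u^{-1})|\,dA$. By the Cauchy--Schwarz inequality and~\eqref{eq:energy}, for every open set $U$,
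\[
\diam u(T)\le C\,u^*A(T^*\setminus U)^{1/2}+C\lambda^n\mu(U)^{1/2}.
\]

Now let $T$ be a regular tile for $\lambda$. The tiles $T_k$ with the same level and center are regular for large $k$. Every point of $T$ is a limit of points of $T_k$, and the stars $T_k^*$ accumulate only in $T^*$. So the inequality passes to the limit, with $\mu(\overline U)$ in place of $\mu(U)$. Shrinking $U$ to $N$, we obtain
\begin{equation}\label{eq:tile}
(\diam u(T))^2\le C\,u^*A(T^*\setminus N).
\end{equation}

If a tile is not regular, then its center $x$ satisfies $D(x,\tau s)\le20\delta_n$ for $s\in\Pi$. Since $g(\hf^n\be(s))=p_*$, Lemma~\ref{lem:scales}(a) shows that the tile is close to $p_*$. So for large $n$ the tiles of $\mathcal T_n(K)$ are regular, and their stars lie in a small neighborhood of $K$ which does not contain~$p_*$.

These stars have bounded overlap. Suppose that a lift $s$ of $y_n$ and a lift $t$ of the center of a regular tile satisfy $\rho(s,t)\le2\delta_n$. Then $\beta(s)>18\delta_n$, so the $\rho$-ball of radius $3\delta_n$ about $s$ has measure at most $60\delta_n$. This ball contains the arc of length $\delta_n$ centered at $t$, which bounds the number of centers in $\delta_n\Z$ that can occur. Finally, $y_n$ has two lifts, and each point other than $p_*$ has at most three $g$-preimages $\by$. Summing~\eqref{eq:tile} gives the stated inequality.

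Taking $K=N$ shows that $u(N)$ has zero area if $p_*\notin N$, and the last statement follows by inner regularity.
\end{proof}

\subsection{The Cauchy--Riemann equations}\label{sec:CR}

\begin{notn}[$V$, horizontal and vertical curves]
Write $V=ug\colon\hI\to\hC\subset\R^3$. The \emph{horizontal curves} are the maps $x\mapsto V(x,\omega)$ on the intervals $I_\omega$. For $x\notin\PC$, Remarks~\ref{rems:g}(b) gives a continuous \emph{vertical curve} $\Gamma_x\colon[0,\varphi(x)]\to\hC$ with $V=\Gamma_x\circ\psi$ on $[x]$.
\end{notn}

\begin{lem}\label{lem:LA}
Almost every horizontal curve and almost every vertical curve is of class $W^{1,2}$. Their velocities $v^u$ and $v^s$, regarded as measurable functions on $(S^2,\mu)$, satisfy
\[
|v^u|^2\mu\le u^*A\qquad\text{and}\qquad|v^s|^2\mu\le u^*A.
\]
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a continuous function on $\hC$. For a Markov parameter both inequalities are equalities, since $u$ is conformal in the charts. We deduce discrete inequalities which survive in the limit.

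\emph{Vertical curves.} Let $\Delta_n(y)$ be the diameter of $V(\hf^n[y])$, and let $\chi_n(y)$ be the minimum of $\chi$ on this set. For a Markov parameter and $y\notin\PC$, the set $g(\hf^n[y])$ is the closure of a vertical segment of length $\lambda^{-n}\varphi(y)$, at horizontal position $\lambda^ny$ in a chart of level $n$. The Cauchy--Schwarz inequality on these segments gives
\[
\int_I\chi_n(y)\,\frac{\Delta_n(y)^2}{\lambda^{-n}\varphi(y)}\,\lambda^n\,dy\le\int\chi\,dA.
\]
By Section~\ref{sec:compact}, for almost every $y$ the sets $V_k(\hf_k^n[y])$ converge to $V(\hf^n[y])$ in the Hausdorff metric. By Fatou's lemma the inequality therefore holds for $\lambda$. We rewrite it as
\[
\int_I\ \sum_{f^n(y)=x}\chi_n(y)\,\frac{\Delta_n(y)^2}{\lambda^{-n}\varphi(y)}\,dx\le\int\chi\,dA.
\]
The sets $\psi(\hf^n[y])$ with $f^n(y)=x$ divide $[0,\varphi(x)]$ into intervals of lengths $\lambda^{-n}\varphi(y)$. So the sum bounds the $\chi_n$-weighted energy of the corresponding piecewise linear interpolant of $\Gamma_x$. Taking $\chi=1$, we see that for almost every $x$ a subsequence of the interpolants is bounded in $W^{1,2}$, so that $\Gamma_x\in W^{1,2}$. The derivatives of the interpolants then converge to $v^s$ almost everywhere, and Fatou's lemma gives $\int(\chi\circ u)|v^s|^2d\mu\le\int\chi\,dA$.

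\emph{Horizontal curves.} Let $h>0$ and $h'=\lambda^{-n}h$. For $y\in[h',1-h']$, let $\Delta(y)$ be the distance between $V(\hf^n[y-h'])$ and $V(\hf^n[y+h'])$, and let $\chi_*(y)$ be the minimum of $\chi$ on $V(\hf^n\pi_0^{-1}[y-h',y+h'])$.

For a Markov parameter, suppose that $[y-h',y+h']\subset I_\omega$. The $F^ng$-image of this piece of horizontal arc has length $2h$ in the charts. So, for almost every $\omega$, the quantity $\chi_*(y)\Delta(y)^2$ is at most $4h^2$ times the average of $(\chi\circ u)|v^u|^2$ along it. The remaining points $(y,\omega)$ have measure at most $2Mh'$, and $\Delta\le2$. Integrating with respect to $\hmu$ gives
\[
\int_{h'}^{1-h'}\chi_*\Delta^2\varphi\,dy\le4h^2\int\chi\,dA+Ch'\max\chi.
\]
Fix $n$ and $h'$ and let $k\to\infty$. The functions $\Delta$ and $\chi_*$ are lower semicontinuous in this limit, so the inequality holds for $\lambda$.

Now fix $h$, write the left-hand side as an integral with respect to $\hmu$ by substituting $y=x_n$, and let $n\to\infty$. If $\bx=(x,\omega)$ and $[x-h,x+h]\subset I_\omega$, then the $n$th coordinates of $(x\pm h,\omega)$ are $x_n\pm h'$ in some order. Fatou's lemma therefore gives
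\[
\iint\Big(\min_{|t-x|\le h}\chi(V(t,\omega))\Big)\frac{|V(x+h,\omega)-V(x-h,\omega)|^2}{4h^2}\,dx\,d\nu\le\int\chi\,dA,
\]
the integral being over such $(x,\omega)$. Letting $h\to0$, we conclude as before: first, with $\chi=1$, that almost every horizontal curve is in $W^{1,2}$, and then that $\int(\chi\circ u)|v^u|^2d\mu\le\int\chi\,dA$.
\end{proof}

If $\phi\in L^2(A)$ is a non-negative Borel function, then the lemma shows that $(\phi\circ u)|v^u|$ and $(\phi\circ u)|v^s|$ are $\mu$-integrable. By (A2), \emph{a continuous $W^{1,2}_{\mathrm{loc}}$ function satisfies the chain rule along almost every horizontal and vertical curve}.

\begin{thm}\label{thm:CR}
The measures $u^*A$ and $\mu$ are equivalent. Almost everywhere, $v^u$ and $v^s$ are orthogonal, and
\[
|v^u|^2=|v^s|^2=\frac{d(u^*A)}{d\mu}.
\]
The function $Y=Xu^{-1}$ is in $W^{1,2}_{\mathrm{loc}}(u(\Omega))$, and $\nabla Y=v^u/|v^u|^2$.
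\end{thm}

\begin{proof}
On each compact subset of $u(\Omega)$, the functions $Y_k=X_ku_k^{-1}$ are defined for large $k$ and converge uniformly to $Y$. They satisfy $|\nabla Y_k|^2A=(u_k)_*\mu_k$, so they have energy at most $1$. Hence $Y\in W^{1,2}_{\mathrm{loc}}$. The chain rule gives
\[
\nabla Y\cdot v^u=1,\qquad\nabla Y\cdot v^s=0\qquad\mu\text{-almost everywhere}.
\]
In particular $v^u\ne0$ almost everywhere, so $\mu\ll u^*A$ by Lemma~\ref{lem:LA}. With Lemma~\ref{lem:tiles}, this gives $u^*A=a\mu$ for a positive function $a$.

The level set $\{Y=x\}$ is contained in the curve $\Gamma_x$. So by (A3), for each open $U\Subset\Omega$,
\[
\int_U|\nabla Y|\,a\,d\mu\le\int_I\cH^1\big(u(U)\cap\{Y=x\}\big)\,dx\le\int_U|v^s|\,d\mu.
\]
Hence $a|\nabla Y|\le|v^s|$. Using $|\nabla Y||v^u|\ge1$ and Lemma~\ref{lem:LA}, we obtain
\[
a\le\frac{|v^s|}{|\nabla Y|}\le|v^s||v^u|\le a.
\]
Equality holds throughout. So $|v^u|^2=|v^s|^2=a$, and $\nabla Y$ is parallel to $v^u$, which is therefore orthogonal to $v^s$.
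\end{proof}

\subsection{Uniqueness}\label{sec:unique}

The first part of the next proof adapts the covering argument by which the metric definition of quasiconformality yields absolute continuity on lines~\cite{Geh}.

\begin{thm}\label{thm:unique}
Each parameter has only one limit uniformization.
\end{thm}

\begin{proof}
Let $u$ and $\tilde u$ be two of them, and put $w=\tilde uu^{-1}$. Work in a relatively compact coordinate patch in $\hC\setminus\{u(p_*)\}$, allowing constants to depend on the patch. Let $R$ be a closed rectangle in it, and let $L_t$ be its horizontal segment at height $t$.

The arc $w(L_t)$ is covered by the sets $\tilde u(T)$ for those $T\in\mathcal T_n(u^{-1}R)$ such that $u(T)$ meets $L_t$. Its length is therefore at most the lower limit, as $n\to\infty$, of the sum of their diameters. A tile $T$ contributes only for $t$ in an interval of length at most $C\diam u(T)$. By Fatou's lemma, the Cauchy--Schwarz inequality, and Lemma~\ref{lem:tiles},
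\[
\int\operatorname{length}w(L_t)\,dt\le C\liminf_{n\to\infty}\sum_T\diam u(T)\,\diam\tilde u(T)\le C\big(A(R)\,A(w(R))\big)^{1/2}.
\]
The same holds for vertical segments. So the distributional derivative $dw$ is a measure. Covering a compact set $K$ by small squares with bounded overlap gives $|dw|(K)\le C(A(K)A(w(K)))^{1/2}$. Thus $dw$ is absolutely continuous. By differentiation of measures, $|dw|^2$ is at most $C$ times the density of $w^*A$ with respect to $A$, which is integrable. Hence $w\in W^{1,2}_{\mathrm{loc}}$ away from $u(p_*)$.

By the chain rule, $dw$ sends $v^u$ and $v^s$ to $\tilde v^u$ and $\tilde v^s$. By Theorem~\ref{thm:CR}, it is therefore a similarity $A$-almost everywhere. Since $w$ preserves orientation, Weyl's lemma shows that it is holomorphic away from one point, and so is a M\"obius transformation. It fixes $0$ and $\pm1$, so it is the identity.
\end{proof}

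\section{Proof of the theorem}\label{sec:proof}

Let $u_\lambda$ be the limit uniformization at $\lambda$. For Markov parameters it is the map of Theorem~\ref{thm:markov}, as one sees by taking a constant sequence.

\subsection{The quadratic differential}

In a holomorphic coordinate $z$, regard $v^u$ as a complex number and define
\[
q=(v^u)^{-2}\,dz^2=4\,(\partial Y/\partial z)^2\,dz^2.
\]
The two expressions agree by Theorem~\ref{thm:CR}. That theorem also shows that $q\ne0$ almost everywhere, that $|q|=u_*\mu$, and that almost every horizontal (respectively vertical) curve is a horizontal (respectively vertical) trajectory of $q$.

\begin{proof}[Proof of continuity]
Let $\lambda_k\to\lambda$ be Markov. By Lemma~\ref{lem:limit} and Theorem~\ref{thm:unique}, $u_k\to u$ uniformly. Locally in $u(\Omega)$, we have $\nabla Y_k\to\nabla Y$ weakly in $L^2$, while
\[
|\nabla Y_k|^2A=(u_k)_*\mu_k\to u_*\mu=|\nabla Y|^2A
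\]
weakly as measures. Hence $\nabla Y_k\to\nabla Y$ strongly in $L^2_{\mathrm{loc}}$, and $q_k\to q$ in $L^1_{\mathrm{loc}}(u(\Omega))$. All of the differentials have norm $1$, and $u(\Omega)$ has full measure, so $q_k\to q$ in $L^1$. Since Markov parameters are dense, a diagonal argument gives the continuity of $u_\lambda$ and $q_\lambda$ along arbitrary sequences.
\end{proof}

\begin{proof}[Proof of (a) and (b)]
$G$ is quasiconformal by Lemma~\ref{lem:limit}, and so is differentiable almost everywhere. The map $\hf$ scales the parameters of horizontal and vertical curves by $\lambda$ and $1/\lambda$, so
\begin{equation}\label{eq:frames}
dG(v^u)=\pm\lambda\,v^u\circ F,\qquad dG(v^s)=\pm\lambda^{-1}v^s\circ F.
\end{equation}
The vectors $v^u$ and $v^s$ are orthogonal and of equal length, and $v^u/\overline{v^u}=\overline q/|q|$. This proves~(a).

For (b) it remains to pass from curves to whole streamlines. Let $\bx=(x,\omega)$ be a typical thread. By Poincar\'e recurrence, $\hf^{-n}\bx$ is infinitely often at a definite distance from the ends of its horizontal arc, so the $F^ng$-images of these arcs exhaust the unstable streamline through $g\bx$. The streamline is thus a locally finite concatenation of arcs whose itineraries are obtained from $\omega$ by changing an initial word. These countably many operations preserve $\nu$-null sets, so for almost every $\bx$ all of the arcs give trajectories. Similarly, the stable streamline is exhausted by the sets $F^{-n}g([f^n(x)])$. It is therefore made up of arcs $g([y])$ with $y$ in the grand orbit of $x$, and the grand orbit of a null set is null.
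\end{proof}

\subsection{Extremality}

\begin{proof}[Proof of (c)]
Here constants may depend on $\lambda$ and on the conjugacy. Suppose that $H=hFh^{-1}$ is $K$-quasiconformal.

Choose an interval $J$ which is crossed by a set of horizontal arcs of positive $\nu$-measure. By Theorem~\ref{thm:measures}(b), their itineraries begin with at least $C^{-1}\lambda^n$ different words of length $n$. So $I$ contains at least this many intervals, with disjoint interiors, which $f^n$ maps onto $J$. By Lemma~\ref{lem:balls} there are $x,x'\in J$ with $D(x,x')>0$. The compact sets $g([x])$ and $g([x'])$ are then disjoint, by Lemma~\ref{lem:D}.

The function $X$ is not locally constant on $\Omega$. So there are two disks in one component of $\Omega$, and a non-trivial interval $J'$, such that $X$ lies below $J'$ on one disk and above it on the other. The $h$-images of the curves in $\Omega$ joining these disks form a family $\mathcal G$ of positive conformal modulus.

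Choose $j$ with $f^j(J')=I$. Along each of the curves, $f^{n+j}\circ X$ passes between $x$ and $x'$ at least $C^{-1}\lambda^n$ times. So its $F^{n+j}$-image passes between $g([x])$ and $g([x'])$ at least this often, and every curve of $H^{n+j}(\mathcal G)$ has spherical length at least $C^{-1}\lambda^n$. Therefore
\[
0<\operatorname{mod}\mathcal G\le K^{n+j}\operatorname{mod}H^{n+j}(\mathcal G)\le CK^{n+j}\lambda^{-2n}
\]
for all $n$, and $K\ge\lambda^2$.

Now suppose that $w$ is quasiconformal and that $H=wGw^{-1}$ has distortion $\lambda^2$. Put $R=|dw(v^u)|/|dw(v^s)|$. By~\eqref{eq:frames}, the factors by which $dH$ stretches $dw(v^u)$ and $dw(v^s)$ have ratio $\lambda^2(R\circ F)/R$. Hence $R\circ F\le R$, and $R$ is constant because $\mu$ is invariant and ergodic. The ratio is therefore equal to the distortion of $H$. So $dw(v^u)$ and $dw(v^s)$ are the principal directions of $dH$, and are orthogonal. Thus $w$ has Beltrami coefficient $\frac{R-1}{R+1}\,\overline q/|q|$.
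\end{proof}

\subsection{Typical parameters}

\begin{proof}[Proof of (d)]
For Markov parameters, $q$ is $d\zeta^2$ in the charts, so it is holomorphic outside $u(E)$. The parameters for which the orbit of $c$ is dense form a $G_\delta$ set, which has full measure by the theorem of Brucks and Misiurewicz~\cite{BrM}. Take such a parameter, and suppose that $q$ is meromorphic on some open set.

Since $q\ne0$ almost everywhere and $\Omega$ is dense, there is a holomorphic coordinate $\zeta$ on a rectangle $U\subset u(\Omega)$ with $q=d\zeta^2$. By Theorem~\ref{thm:CR}, $\nabla Y$ is horizontal in this coordinate, so $Y$ is a function of $\operatorname{Re}\zeta$. As $Y$ is injective along any horizontal curve in $U$, this function is injective on some interval. Shrinking $U$, we may assume that $Y$ is injective on each line $\operatorname{Im}\zeta=\mathrm{const}$.

The open set $V^{-1}(U)$ contains all threads whose $m$th coordinate lies in some interval, for some $m$. Since the orbit of $c$ is dense, it contains $\hf^r[c]$ for some $r\ge1$. The horizontal arcs with $c$ interior to $I_\omega$ have positive measure: to see this, iterate a set of arcs of positive measure over a common interval until that interval first contains $c$ in its interior.

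For almost every such $\omega$, the curve $\Gamma(x)=V(\hf^r(x,\omega))$ is a concatenation of pieces of horizontal trajectories. For $x$ near $c$ it lies in $U$, and hence in a line $\operatorname{Im}\zeta=\mathrm{const}$. But
\[
Y(\Gamma(x))=f^r(x)=f^r(\hx)=Y(\Gamma(\hx)),
\]
so $\Gamma(x)=\Gamma(\hx)$, and hence $g(x,\omega)=g(\hx,\omega)$, for all $x$ near $c$. Thus the non-trivial fibers of $g$ have positive measure, contradicting Remarks~\ref{rems:g}(a).
\end{proof}

\end{document}
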